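\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, times}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\E}[1]{\mathbf{E}\left\{#1\right\}}
\newcommand{\Prob}[1]{\mathbf{P}\left\{#1\right\}}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\tod}{\stackrel{d}{\longrightarrow}}

\title[Optimal subtrees of Galton-Watson trees]{Optimal subtrees of Galton-Watson trees with applications to 2-trees, separable permutations and cographs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{branching processes, heavy path, max-type recursions, stable trees, longest cycle, longest increasing subsequence, cographs}

\begin{document}

\begin{abstract}
At each node of a conditional Galton-Watson tree of size $n$, a random rule lists the sets of children that may be kept together. We find the size of the largest subtree obeying all the rules: divided by $n^\theta$, it converges in distribution to a positive, non-constant random variable. The exponent is explicit, and the limit is universal up to a scale factor. Under a moment condition, both depend only on the proportion of compatible pairs of siblings. The theorem also covers the largest $k$-ary subtree when the offspring law has a power tail and infinite variance. It follows that the longest increasing subsequence of a uniform separable permutation, the largest clique of a uniform labeled cograph, and the longest cycle through a random edge of a uniform $2$-tree all have order $n^{0.8152\ldots}$ and share one limit law.
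\end{abstract}

\maketitle

\section{Introduction}

Let $\T$ be a Galton-Watson tree whose offspring variable $\xi$ has mean one, and let $\tau_n$ be $\T$ conditional on having size $n$. How much of $\tau_n$ can be kept if each node may keep only some of its children? Devroye, Holmgren and Sulzbach \cite{DHS} let every node keep the two children with the largest subtrees. They proved that, if $\E{\xi^5}<\infty$, the resulting $2$-heavy tree has linear size with high probability, and deduced that uniform Apollonian networks contain paths of linear length.

That construction succeeds because three large subtrees rarely meet at one node, so the constraint is invisible on large scales. Our subject is the opposite situation, in which a choice must be made at every scale. The optimum is then a fractional power of $n$, and subtree sizes no longer tell us which choice is best.

\subsection{Rules and values}\label{sec:rules}
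A \emph{rule} consists of
\begin{itemize}
\item a number $\xi$ of children and an integer weight $w\geq 0$;
\item a family $\A$ of \emph{admissible} subsets of $\{1,\dots,\xi\}$, which contains the empty set and all singletons and is closed under taking subsets;
\item a reward $c_A\in[0,w]$ for each $A\in\A$.
\end{itemize}
The nodes of $\T$ carry independent copies of a random rule. We assume that $\E{\xi}=1$ and that the rewards are not almost surely all zero. The \emph{value} of a node whose children have values $x_1,\dots,x_\xi$ is
\begin{align}\label{rec}
\Phi(x_1,\dots,x_\xi)=\max_{A\in\A}\Big(c_A+\sum_{i\in A}x_i\Big).
\end{align}
The size $|\T|$ is the sum of all weights. We write $X$ for the value of the root of $\T$, and $X_n$ for that of $\tau_n$. When all weights and rewards equal one, $|\T|$ is the number of nodes, and $X_n$ is the size of the largest subtree of $\tau_n$ in which every node has an admissible set of children.

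We work in one of two settings. Each comes with three parameters $(\gamma,k,\kappa)$.
\begin{itemize}
\item[(F)] \emph{Finite variance.} We have $\E{\xi^5}<\infty$, $\E{w^2}<\infty$, $\sigma^2:=\E{\xi(\xi-1)}>0$ and
\begin{align}\label{defp}
p:=\frac{2}{\sigma^2}\,\E{|\{A\in\A:|A|=2\}|}\in(0,1).
\end{align}
We set $\gamma=k=2$ and $\kappa=2p$.
\item[(S)] \emph{Stable.} We have $\Prob{\xi>x}=cx^{-\gamma}(1+O(x^{-\eta}))$ for some $1<\gamma<2$ and $c,\eta>0$. All weights are one, and the admissible sets are those with at most $k$ elements, for a fixed $k\geq2$. We set $\kappa=\Gamma(k-\gamma)/\Gamma(-\gamma)$.
\end{itemize}
In both, we require that $|\T|$ takes its values in an arithmetic progression $I$ along which, for some $c>0$,
\begin{align}\label{llt}
q_n:=\Prob{|\T|=n}\sim c\,n^{-1-1/\gamma}.
\end{align}
For unit weights this is automatic, by Dwass' formula \cite{Dwass} and Gnedenko's local limit theorem \cite[Theorem 4.2.1]{IL}.

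\subsection{Heavy subtrees and optimal subtrees}
The two values of $p$ excluded in \eqref{defp} are familiar. With unit weights and rewards, $p=0$ makes $X_n-1$ the height, which has order $\sqrt n$. For $p=1$ the $2$-heavy tree obeys the rules, so $X_n$ has order $n$ by \cite{DHS}.

Between these, one model has been solved: the uniform full binary tree with $n$ leaves, in which each pair of siblings is admissible independently with probability $p$ and only leaves carry weight and reward. Its value is the length of the longest increasing subsequence in a sample from the Brownian separable permuton. Borga, Da Silva and Gwynne \cite{BDG} proved power-law bounds for it. Their lower bound, about $n^{0.812}$ for $p=1/2$, comes from keeping the heavier side in each conflict. Adhikari, Borga, Budzinski, Da Silva and S\'enizergues \cite{ABBDS} then found the exact exponent and proved almost sure convergence to a function of the permuton. Theirs is the closest earlier work. The exponent \eqref{expF} below is due to them, as is the idea of reading it from the law of the value of the unconditional tree.

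That result does not pass to other trees through convergence to the continuum random tree. The optimum depends on choices at all scales, and the continuum tree describes only the largest ones. For max-type recursions in general, see Aldous and Bandyopadhyay \cite{AB}.

\subsection{The exponent and main results}
Let $M$ be the measure with density $\kappa a_k^{\gamma-k}$ on $\{0<a_1<\dots<a_k\}$, and put
\begin{align}\label{defJ}
D_\rho=\Big\{1<a_1<\dots<a_k:\ \sum_{i=1}^k a_i^{-\rho}>1\Big\},\qquad J(\rho)=M(D_\rho).
\end{align}
The equation $J(r)=1$ has a unique solution. We set $\theta=r/\gamma$, which will turn out to lie in $(1-1/\gamma,1)$. Our main result, Theorem \ref{thm:main}, states that under (F) or (S) there is a constant $c>0$ with
\begin{align}\label{mainintro}
\frac{X_n}{c\,n^{\theta}}\tod W.
\end{align}
The limit is almost surely positive and finite, and has unbounded support. Its law depends only on $p$ under (F), where we call it $W_p$, and only on $(\gamma,k)$ under (S).

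Under (F), the exponent $\theta=\theta(p)$ is the solution in $(1/2,1)$ of
\begin{align}\label{expF}
\frac{\Gamma(1-1/\theta)}{\Gamma(1-1/(2\theta))^2}=-\frac{p}{1-p},\qquad \theta(1/2)=0.8152\ldots
\end{align}
The model of \cite{ABBDS} satisfies (F), so $W_p$ is distributed like a multiple of the limit found there. We use no result of that paper, and thus also obtain a short proof of the distributional form of its theorem.

Under (S), \eqref{mainintro} describes the largest $k$-ary subtree. Since $\theta<1$, the linear bound of \cite{DHS} fails there for every $k$ and every way of choosing the subtree. For $k=2$, the exponent solves
\begin{align}\label{expS}
(\gamma-1)\int_0^1\big((1+t^{\gamma\theta})^{1/\theta}-1\big)\,t^{-\gamma}\,dt=1.
\end{align}
For example, $\theta\approx0.78$ when $\gamma=3/2$. We do not compute $c$, and we do not prove convergence jointly with the tree.

The proof rests on a comparison principle for the quantile function of $X$ (Section \ref{sec:prelim}). Testing it against near-powers gives the exact tail of $X$ (Sections \ref{sec:root} and \ref{sec:tail}). This use of barriers and touching points is borrowed from the theory of nonlocal equations; see \cite{CS}. A second comparison gives the joint behaviour of $X$ and $|\T|$ (Section \ref{sec:joint}). Finally, a walk down the heavy path allows us to fix the size (Section \ref{sec:heavy}).

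\subsection{Two-trees, separable permutations and cographs}
An Apollonian network grows by joining a new vertex to the three corners of a face. A \emph{$2$-tree} grows from a single edge by joining a new vertex to the two ends of an edge. In contrast with the linear paths of \cite{DHS}, we show that the longest cycle of a uniform labeled $2$-tree on $n$ vertices has order $n^{\theta(1/2)}$.

A permutation is \emph{separable} if it avoids the patterns $2413$ and $3142$. A \emph{cograph} is a graph without an induced path on four vertices. Let $\mathrm{LIS}_n$ be the length of the longest increasing subsequence of a uniform separable permutation of size $n$, and $\omega_n$ the clique number of a uniform labeled cograph on $n$ vertices. Bassino et al.\ \cite{BBD} proved that both are $o(n)$ in probability, and their true order was the question behind \cite{BDG, ABBDS}. Those two papers treat samples from the limit objects. To our knowledge, the question has remained open for the uniform models. We prove that
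\begin{align*}
\frac{\mathrm{LIS}_n}{n^{\theta(1/2)}}\tod c_1W_{1/2},\qquad \frac{\omega_n}{n^{\theta(1/2)}}\tod c_2W_{1/2}.
\end{align*}
The first statement extends, with a suitable $p$, to every substitution-closed class in the standard regime of \cite{BBF}. These results are in Section \ref{sec:appl}.

\subsection{Notation}
For $0\leq s\leq1$, let $\varphi(s)=\E{s^\xi}$ and $\psi(s)=\varphi(1-s)-1+s$. The function $\psi$ is strictly increasing and $\psi(0)=0$. For $x\geq0$ and $s>0$, let
$$u(x)=\Prob{X>x},\qquad Q(s)=\inf\{x\geq0:u(x)\leq s\}.$$
Thus $Q$ is non-increasing, it vanishes on $[1,\infty]$, and $Q(s)>x$ if and only if $s<u(x)$. The variables $U_1,U_2,\dots$ are uniform on $(0,1)$, independent of each other and of the rule at the root. We realize the values of the children of the root as $Q(U_1),\dots,Q(U_\xi)$, so that $X=\Phi(Q(U_1),\dots,Q(U_\xi))$. An empty minimum is $\infty$ and an empty maximum is $0$. Sizes $n$ tend to infinity in $I$. The letters $c$ and $C$ denote positive constants that may change from line to line.

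\section{Preliminary results and the crossing identity}\label{sec:prelim}

We first check that the exponent is well defined.

\begin{lem}\label{lem:J}
The function $J$ is a decreasing bijection from $(\gamma-1,\infty)$ onto $(0,\infty)$. On each compact subinterval, $J(\rho)-J(\rho')\geq c(\rho'-\rho)$ for $\rho\leq\rho'$.
\end{lem}
\begin{proof}
Put $t_i=a_1/a_i$. Since $M$ is homogeneous of degree $\gamma$, it has the form $\gamma a_1^{\gamma-1}da_1\,\nu(dt)$, where $\nu$ has a positive density on $\{1>t_2>\dots>t_k>0\}$. The set $D_\rho$ is given by $1<a_1<\|t\|_\rho:=(\sum_{i=1}^k t_i^\rho)^{1/\rho}$. Hence
$$J(\rho)=\int\big(\|t\|_\rho^\gamma-1\big)\,\nu(dt).$$
Under $M$, the pair $(a_1,a_2)$ has density proportional to $a_2^{\gamma-2}$. So, under $\nu$, the coordinate $t_2$ has density proportional to $t_2^{-\gamma}$. The integrand has order $t_2^\rho$, so $J(\rho)$ is finite exactly when $\rho>\gamma-1$. Moreover, the integrand has a continuous, strictly negative derivative in $\rho$, and tends to zero as $\rho\to\infty$. Monotone and dominated convergence give the first claim. For the second, restrict the integral of the difference to a compact set.
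\end{proof}

For $k=2$ we have $\nu(dt)=(\kappa/\gamma)t_2^{-\gamma}dt_2$, which gives \eqref{expS}. Under (F), with $\beta=1/\rho$,
$$J(\rho)=p\beta\int_0^1\big((1-y)^{-\beta}-1\big)y^{-\beta-1}dy=p\Big(1-\frac{\Gamma(1-\beta)^2}{\Gamma(1-2\beta)}\Big).$$
This gives \eqref{expF}. As $J(2)=p<1$, it also shows that $1<r<2$ under (F).

From now on, fix $r_0\in(\gamma-1,r)$ and a sufficiently small $\eta>0$. Let $N_k$ be the number of ordered $k$-tuples of distinct children of the root that form an admissible set. Put $f(s)=\E{N_k(1-s)^{\xi-k}}$. For some $c_\psi>0$, uniformly in $0<s\leq1$,
\begin{align}\label{expand}
\begin{split}
&\psi(s)=c_\psi s^\gamma(1+O(s^\eta)),\qquad f(s)=\kappa c_\psi s^{\gamma-k}(1+O(s^\eta)),\\
&\psi'(s)=\Theta(s^{\gamma-1}),\qquad \psi''(s)=O(s^{\gamma-2}).
\end{split}
\end{align}
These routine expansions are verified in Appendix A.

Say that the root \emph{crosses} the level $x$ on the event
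$$\mathcal C_x=\Big\{\max_{i\leq\xi}Q(U_i)\leq x<X\Big\}.$$
Singletons are admissible, so a node has at least the value of each of its children. Therefore
\begin{align}\label{cross}
\Prob{\mathcal C_x}=u(x)-\big(1-\varphi(1-u(x))\big)=\psi(u(x)).
\end{align}
To use this identity, define the \emph{flux}
$$F(s,x)=\frac{1}{\psi(s)}\,\Prob{\min_{i\leq\xi}U_i>s,\ X>x}.$$
It involves $Q$ only on $(s,1)$, and it increases with $Q$. The next lemma is our comparison principle. It requires no regularity of the law of $X$.

\begin{lem}\label{lem:touch}
Let $0<S\leq1$, and let $g$ be positive, continuous and decreasing on $(0,S]$.
\begin{itemize}
\item[(i)] If $\{t\in(0,S]:Q(t)>g(t)\}$ is non-empty with supremum $s$, then $F(s,g(s))\geq1$.
\item[(ii)] If $\{t\in(0,S]:Q(t)<g(t)\}$ is non-empty with supremum $s$, then $F(s,g(s))\leq1$.
\end{itemize}
\end{lem}
\begin{proof}
The probability in the definition of $F(s,x)$ is non-increasing in $s$, while $\psi(s)$ increases. By \eqref{cross}, they agree at $s=u(x)$. So $F(s,x)\geq1$ if $s\leq u(x)$, and $F(s,x)\leq 1$ if $s\geq u(x)$.

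In (i), there are $t\leq s$ arbitrarily close to $s$ with $Q(t)>g(t)\geq g(s)$, and hence with $t<u(g(s))$. Thus $s\leq u(g(s))$. In (ii), there are such $t$ with $Q(s)\leq Q(t)<g(t)$. Thus $Q(s)\leq g(s)$, that is, $s\geq u(g(s))$.
\end{proof}

\section{Subtrees of the root: bounds on the flux}\label{sec:root}

We now estimate $F(s,x)$ when $Q$ is bounded on one side by a power. Fix a scale $s$. Let $V_1<V_2<\cdots$ be the numbers $U_i/s$, $i\leq\xi$, in increasing order, with $V_i=\infty$ for $i>\xi$, and write $V=(V_1,\dots,V_k)$. Let $\chi$ be the indicator that the children corresponding to $V_1$ and $V_2$ exist and form an admissible pair. Let $\mathbf 1_F$ be $1$ under (F) and $0$ under (S). From \eqref{rec},
\begin{align}\label{sandwich}
0\leq X-\Big(Q(sV_1)+\chi\sum_{i=2}^kQ(sV_i)\Big)\leq w+\mathbf 1_F\,\xi\, Q(sV_3).
\end{align}
This suggests a main term and, for a cutoff $K\in[1,\infty]$, an error term:
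$$Y_\rho=V_1^{-\rho}+\chi\sum_{i=2}^kV_i^{-\rho},\qquad Z=s^{r_0}w+\max(V_2,K)^{-r_0}+\mathbf 1_F\,\xi\,V_3^{-r_0}.$$
The following proposition does not involve $Q$. Its proof is in Appendix A.

\begin{prop}\label{prop:root}
Uniformly in $\rho\in[r_0,2r]$ and in Borel sets $D\subseteq D_{r_0}$, as $s\to0$,
\begin{align}
\Prob{\chi=1,\ V\in D}&=\psi(s)\big(M(D)+O(s^\eta)\big),\label{dens}\\
\Prob{V_1>1,\ Y_\rho>1}&=\psi(s)\big(J(\rho)+O(s^\eta)\big).\label{ideal}
\end{align}
For each $B\geq1$ there is $C$ such that, for $s\leq1/C$, $K\geq C$ and $\rho\in[r_0,2r]$,
\begin{align}\label{layer}
\Prob{BZ>1/2}+\Prob{V_1>1,\ |Y_\rho-1|\leq BZ}\leq C\psi(s)(s^\eta+K^{-\eta}).
\end{align}
\end{prop}

\begin{cor}\label{cor:flux}
For each $B\geq1$ there is $C$ such that the following holds for $s\leq1/C$, $K\in[C,\infty]$, $\rho\in[r_0,2r]$ and $x>0$, with $\eps=C(s^\eta+K^{-\eta})$.
\begin{itemize}
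\item[(i)] Suppose that $Q(sa)\leq xa^{-\rho}$ for $1<a\leq K$, that $Q(sa)\leq Bxa^{-r_0}$ for all $a>1$, and that $x\geq s^{-r_0}/B$. Then
$$\Prob{V_1>1,\ X>x,\ Y_\rho\leq1}\leq\eps\psi(s)\quad\text{and}\quad F(s,x)\leq J(\rho)+\eps.$$
\item[(ii)] Suppose that $Q(sa)\geq xa^{-\rho}$ for $1<a\leq K$. Then $F(s,x)\geq J(\rho)-\eps$.
\end{itemize}
\end{cor}
\begin{proof}
In (i), \eqref{sandwich} gives $X/x\leq Y_\rho+kBZ$ when $1<V_1\leq K$. When $V_1>K$, it gives $X/x\leq BK^{-r_0}+kBZ\leq 1/2+kBZ$. So $V_1>1$, $X>x$ and $Y_\rho\leq1$ force one of the two events in \eqref{layer}, with $kB$ in place of $B$. This is the first bound, and \eqref{ideal} gives the second.

In (ii), suppose that $V_1>1$ and $Y_\rho>1$. Then $V_1\leq k^{1/\rho}\leq K$, and \eqref{sandwich} gives $X/x\geq Y_\rho-kZ$. Hence $X>x$ unless $|Y_\rho-1|\leq kZ$. Apply \eqref{ideal} and \eqref{layer} again.
\end{proof}

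\section{The unconditional tree}\label{sec:tail}

In this section we show that the tail of $X$ is a pure power, with no slowly varying or periodic factor.

\begin{thm}\label{thm:tail}
Under (F) or (S), there is $c_*\in(0,\infty)$ such that $Q(s)\sim c_*s^{-r}$ as $s\to0$. Equivalently,
$$\Prob{X>x}\sim(x/c_*)^{-1/r},\quad x\to\infty.$$
Furthermore, $\gamma-1<r<\gamma$.
\end{thm}

Write $R(s)=s^rQ(s)$. We first show that if $R$ is nearly constant on one long interval, then it stays so down to zero. We then find such intervals.

\subsection{Barriers}
Put $e_K=K^{-\eta/2}(\log K+1/\eta)$, which tends to zero as $K\to\infty$.

\begin{lem}\label{lem:barrier}
For each $B\geq1$ there is $K_0$ such that the following holds for all $K_0\leq K<\infty$, $0<S\leq1$ and $b>0$.
\begin{itemize}
\item[(i)] If $R\leq b$ on $[S/K,S]$, $R\leq Bb$ on $[S,1]$, and $b\geq1/B$, then $R\leq b\exp(e_K)$ on $(0,S]$.
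\item[(ii)] If $R\geq b$ on $[S/K,S]$, then $R\geq b\exp(-e_K)$ on $(0,S]$.
\end{itemize}
\end{lem}
\begin{proof}
Take $K_0$ so large that $K_0^{-\eta/2}\leq r-r_0$. On $(0,S]$, define
$$\eps(t)=K^{-\eta/2}\min\big(1,(Kt/S)^\eta\big),\qquad g_\pm(s)=b\,s^{-r}\exp\Big(\pm\int_s^S\eps(t)\,\frac{dt}{t}\Big).$$
Both $g_+$ and $g_-$ decrease, and the integral is at most $e_K$. Since $\eps(\cdot)$ is non-decreasing,
\begin{align}\label{slopes}
g_+(sa)\leq g_+(s)\,a^{-r-\eps(s)},\qquad g_-(sa)\geq g_-(s)\,a^{-r+\eps(s)},\qquad 1\leq a\leq S/s.
\end{align}
For $s\leq S/K$ we also have $s^\eta+(s/S)^\eta\leq2K^{-\eta/2}\eps(s)$.

For (i), it suffices to show $Q\leq g_+$ on $(0,S]$. If this fails, let $s$ be the supremum of the points of failure, and let $x=g_+(s)$. Then $s\leq S/K$, and $F(s,x)\geq1$ by Lemma \ref{lem:touch}. On the other hand, Corollary \ref{cor:flux}(i) applies with cutoff $S/s$ and $\rho=r+\eps(s)$. Indeed, \eqref{slopes} covers $a\leq S/s$, we have $Q(sa)\leq Bb(sa)^{-r}\leq Bxa^{-r}$ for larger $a$, and $x\geq s^{-r}/B$. With Lemma \ref{lem:J}, we get
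$$F(s,x)\leq1-c\,\eps(s)+2CK^{-\eta/2}\eps(s)<1$$
if $K_0$ is large enough. This is a contradiction.

For (ii), let $s$ be the supremum of the points where $Q<g_-$, if there are any. Lemma \ref{lem:touch} gives $F(s,g_-(s))\leq1$. Corollary \ref{cor:flux}(ii) with $\rho=r-\eps(s)$ gives $F(s,g_-(s))>1$ in the same way.
\end{proof}

Apply (i) with $S=B=1$ and $b$ large. Then apply (ii) with some $S<u(0)$, so that $Q(S)>0$, and $b$ small. We obtain
\begin{align}\label{bounded}
\sup_{0<s\leq1}R(s)<\infty,\qquad\liminf_{s\to0}R(s)>0.
\end{align}

\subsection{Flat intervals}
The points $s_j$ below are a one-sided version of P\'olya peaks; compare \cite[Section 2.5]{BGT}.

\begin{lem}\label{lem:flat}
There are $s_j\to0$ and $x_j>0$ such that $Q(s_ja)/x_j\to a^{-r}$, locally uniformly in $a\in(1,\infty)$.
\end{lem}
\begin{proof}
Let $r_0\leq\rho_j<r$ with $\rho_j\to r$, and put $g_j(t)=jt^{-\rho_j}$. By \eqref{bounded}, $Q>g_j$ near zero. Let $s_j$ be the supremum of the points where $Q>g_j$, and let $x_j=g_j(s_j)$. Then $s_j\to0$, $x_j\geq s_j^{-r_0}$, and
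\begin{align}\label{peak}
Q(s_ja)\leq x_ja^{-\rho_j}\quad(a>1),\qquad F(s_j,x_j)\geq1.
\end{align}
By monotonicity it is enough to prove pointwise convergence. Suppose that it fails. By \eqref{peak} and the monotonicity of $Q$, there are then $\zeta\in(0,1)$ and an open interval $L\subseteq(1,\infty)$ such that, along a subsequence, $Q(s_ja)/x_j\leq a^{-r}-\zeta$ for all $a\in L$.

The points of $D_r$ with a coordinate in $L$ and with $\sum_i a_i^{-r}<1+\zeta/2$ form a non-empty open set. Let $D$ be a compact subset of it with $M(D)>0$. Work at scale $s_j$ with $K=\infty$. On the event $\{\chi=1,V\in D\}$ we have $Y_{\rho_j}>1$, whereas \eqref{sandwich} gives
$$X/x_j\leq1-\zeta/2+o(1)+Z.$$
So, for large $j$, this event contributes to the flux only if $Z>\zeta/4$, which has probability $o(\psi(s_j))$ by \eqref{layer}. The first bound in Corollary \ref{cor:flux}(i), together with \eqref{dens} and \eqref{ideal}, now yields
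$$F(s_j,x_j)\leq J(\rho_j)-M(D)+o(1)=1-M(D)+o(1).$$
This contradicts \eqref{peak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
By \eqref{bounded}, we can fix $B$ such that $b\geq1/B$ and $\sup R\leq Bb$ whenever $b\geq\frac12\liminf_{s\to0}R(s)$. Let $K\geq K_0$. By Lemma \ref{lem:flat}, the ratio of the supremum to the infimum of $R$ on $[2s_j,2Ks_j]$ tends to one. Both parts of Lemma \ref{lem:barrier}, with $S=2Ks_j$ and $j\to\infty$, give
$$\limsup_{s\to0}R(s)\leq\exp(2e_K)\liminf_{s\to0}R(s).$$
Letting $K\to\infty$ shows that $R$ converges.

It remains to show $r<\gamma$ under (S). Since $X\leq|\T|$, \eqref{llt} and the tail just obtained give $r\leq\gamma$ for every $k$. Integrating out $a_{k+1}$ turns the measure $M$ for $k+1$ into the one for $k$. Hence $J$, and with it $r$, is strictly increasing in $k$. So $r<\gamma$.
\end{proof}

\section{Value and size}\label{sec:joint}

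We next bring in the size through its Laplace transform. For $\lambda>0$, let
$$\delta=\delta(\lambda)=1-\E{e^{-\lambda|\T|}},\qquad m(t)=\E{e^{-\lambda|\T|}\ \Big|\ X=Q(t)},\quad 0<t<1.$$
From $1-\delta=\E{e^{-\lambda w}(1-\delta)^\xi}$ we get, as $\lambda\to0$,
\begin{align}\label{delta}
\psi(\delta)\sim\lambda\E{w},\qquad\delta\sim(\lambda\E{w}/c_\psi)^{1/\gamma}.
\end{align}
For $0\leq a\leq1/\delta$, define
$$h_\lambda(a)=\frac1\delta\Big(1-\int_{\delta a}^1m(t)\,dt\Big)=1+\int_0^am(\delta t)\,dt.$$
This function is non-decreasing and $1$-Lipschitz, with $h_\lambda(0)=1$ and $h_\lambda(a)\geq a$. Let $\mathcal H$ be the class of functions on $[0,\infty)$ with these four properties. By definition,
\begin{align}\label{hmeaning}
\E{e^{-\lambda|\T|}\mathbf 1_{\{X\leq x\}}}=1-\delta\, h_\lambda\big(u(x)/\delta\big).
\end{align}

\begin{prop}\label{prop:h}
There is exactly one $h\in\mathcal H$ such that, for all $s>0$,
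\begin{align}\label{heq}
\kappa\int_{sD_r}h(a_k)^{\gamma-k}\prod_{i=1}^kh'(a_i)\,da=h(s)^\gamma-1.
\end{align}
As $\lambda\to0$, we have $h_\lambda\to h$ locally uniformly.
\end{prop}
\begin{proof}
By the Arzel\`a-Ascoli theorem, it suffices to show that every subsequential limit $h$ solves \eqref{heq}, and that \eqref{heq} has at most one solution in $\mathcal H$.

Fix $s>0$ and put $x=c_*(\delta s)^{-r}$. By Theorem \ref{thm:tail}, $u(x)/\delta\to s$. Let $v=\delta h_\lambda(u(x)/\delta)$, so that $v/\delta\to h(s)$ along the subsequence. By \eqref{hmeaning} and the independence of the subtrees of the root,
$$\E{e^{-\lambda|\T|}\mathbf 1_{\mathcal C_x}}=\E{e^{-\lambda w}(1-v)^\xi}-(1-v)=\psi(v)-(1+o(1))\lambda\E{w}.$$
Condition on the rule and on the values of the children, and use \eqref{delta}. This gives
\begin{align}\label{tilted}
\frac1{\psi(\delta)}\,\E{e^{-\lambda w}\mathbf 1_{\mathcal C_x}\prod_{i\leq\xi}m(U_i)}\to h(s)^\gamma-1.
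\end{align}

Let $D\subseteq D_r$ be compact, and let $G=\{\chi=1,V\in D\}$ at scale $\delta s$. By Theorem \ref{thm:tail} and \eqref{sandwich}, $G\subseteq\mathcal C_x$ for small $\lambda$. By \eqref{cross} and \eqref{dens},
\begin{align}\label{rest}
\Prob{\mathcal C_x\setminus G}/\psi(\delta)\to s^\gamma(1-M(D)).
\end{align}
On $G$, we may drop the factor $e^{-\lambda w}$ at a cost $o(\psi(\delta))$. This is clear under (S), and under (F) the cost is at most $C\delta^2\E{(1-e^{-\lambda w})\xi^2}$. Now choose the $k$ children with the smallest $U_i$ and integrate over the others:
$$\E{\mathbf 1_G\prod_{i\leq\xi}m(U_i)}=\delta^k\int_{sD}f\big(\delta h_\lambda(a_k)\big)\prod_{i=1}^kh_\lambda'(a_i)\,da.$$
The products $\prod_i h_\lambda'(a_i)$ are bounded by one, and their integrals over boxes converge. So they converge weak-$*$ to $\prod_i h'(a_i)$. By \eqref{expand}, the last display divided by $\psi(\delta)$ therefore tends to the left-hand side of \eqref{heq}, with $D$ in place of $D_r$. Let $D$ increase to $D_r$. Since $M(D_r)=1$, \eqref{tilted} and \eqref{rest} give \eqref{heq}.

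For uniqueness, denote the left-hand side of \eqref{heq} by $\Lambda_s(h)$. Let $h^{-1}(b)=\min\{a:h(a)\geq b\}$. For any positive, non-decreasing, unbounded Lipschitz function $h$, the substitution $b_i=h(a_i)$ gives
$$\Lambda_s(h)=M\Big\{b:\ b_1>h(s),\ \sum_{i=1}^k h^{-1}(b_i)^{-r}>s^{-r}\Big\}.$$
Hence $\Lambda_s(\tilde h)\geq\Lambda_s(h)$ whenever $\tilde h\geq h$ on $[s,\infty)$ and $\tilde h(s)=h(s)$.

Let $h_1,h_2\in\mathcal H$ be solutions, and let $\alpha>1$. We have $\alpha h_2>h_1$ at zero. The same holds near infinity, because $a\leq h_i(a)\leq a+1$. If $\alpha h_2$ and $h_1$ meet, let $s>0$ be their last meeting point. Then
$$h_1(s)^\gamma-1=\Lambda_s(h_1)\leq\Lambda_s(\alpha h_2)=\alpha^\gamma\Lambda_s(h_2)=h_1(s)^\gamma-\alpha^\gamma,$$
which is false. So $\alpha h_2>h_1$ everywhere. Letting $\alpha\downarrow1$ and exchanging the indices gives $h_1=h_2$.
\end{proof}

\section{The heavy path and the conditional tree}\label{sec:heavy}

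Let $\Pi(dz)=z^{-1-1/\gamma}dz/(\gamma\Gamma(1-1/\gamma))$ on $(0,\infty)$, so that $\int(1-e^{-tz})\Pi(dz)=t^{1/\gamma}$. We can now state the main result in full.

\begin{thm}\label{thm:main}
Assume (F) or (S), together with \eqref{llt}. Let $\theta=r/\gamma$ and $\bar c=c_*(c_\psi/\E{w})^\theta$. As $n\to\infty$ in $I$,
$$\frac{X_n}{\bar c\,n^\theta}\tod W,$$
where $0<W<\infty$ almost surely and $W$ has unbounded support. With $h$ as in Proposition \ref{prop:h}, the law of $W$ is characterized by
\begin{align}\label{Wlaw}
\int_0^\infty(1-e^{-z})\,\Prob{z^\theta W\leq s^{-r}}\Pi(dz)=h(s)-s,\quad s>0.
\end{align}
In particular, it depends only on $(\gamma,k,\kappa)$.
\end{thm}

Proposition \ref{prop:h} controls only averages over $n$. To reach a single $n$, we follow the \emph{heavy path}, which starts at the root and always enters the largest subtree. A short initial piece of this path randomizes the size while hardly changing the value.

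\begin{lem}\label{lem:heavy}
The variables $n^\theta/X_n$ are tight as $n\to\infty$. If $n,n'\to\infty$ in $I$ with $n'/n\to1$, then $X_n$ and $X_{n'}$ can be coupled so that $(X_n-X_{n'})/n^\theta\to0$ in probability.
\end{lem}
\begin{proof}
We use the top of Kesten's tree \cite{Kesten}. Take a path of $\ell$ nodes with independent rules, each biased by $\xi$. At each node, a uniformly chosen child continues the path. At the last node this child is left as an empty slot. All other children are roots of independent copies of $\T$, called side trees. Call this structure $\mathcal K$.

Let $\Sigma$ be the total weight of $\mathcal K$, and $N$ the number of side trees. Let $\Delta_i$ be the value that the $i$-th path node would have if its chosen child had value zero. The $\Delta_i$ are independent and identically distributed. By \eqref{rec}, if a tree of value $x$ is put in the slot, the root has a value between $x$ and $x+\Delta$, where $\Delta=\sum_i\Delta_i$.

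Fix $\eps>0$. We claim that there are $\zeta>0$ and $B$ such that, with $\ell=\lfloor\zeta n^{1-1/\gamma}\rfloor$ and $n$ large,
\begin{align}\label{three}
\Prob{\Sigma>n/3}\leq\eps,\qquad\Prob{\Delta>\eps n^\theta}\leq\eps,\qquad\Prob{N<n^{1/\gamma}/B}\leq\eps.
\end{align}
First, by \eqref{expand} and \eqref{delta}, for small $\lambda$,
$$\E{e^{-\lambda\Sigma}}=\E{\xi e^{-\lambda w}(1-\delta)^{\xi-1}}^\ell\geq1-\ell\big(\lambda\E{\xi w}+\psi'(\delta)\big)\geq1-C\ell\lambda^{1-1/\gamma}.$$
Taking $\lambda=1/n$ gives $\Prob{\Sigma>n/3}\leq C\zeta$.

Next, $\E{\min(\Delta_1,y)}\leq Cy^{1-(\gamma-1)/r}$ for $y\geq1$, by Theorem \ref{thm:tail}. Under (F), this follows from the bound $\E{\xi w}+\sigma^2\E{\min(X,y)}$. Under (S), it follows from $\Prob{\Delta_1>y}\leq\psi'(u((y-1)/k))$. By Markov's inequality,
$$\Prob{\Delta>\eps n^\theta}\leq C\ell(\eps n^\theta)^{-(\gamma-1)/r}\leq C\zeta\eps^{-(\gamma-1)/r}.$$
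We fix $\zeta$ so small that the first two claims hold. Finally, $\E{(1-t)^N}=(1-\psi'(t))^\ell\leq\exp(-c\ell t^{\gamma-1})$. Taking $t=Bn^{-1/\gamma}$ bounds the third probability by $C\exp(-c\zeta B^{\gamma-1})$, which is small for large $B$. This proves \eqref{three}.

A node of $\tau_n$ whose subtree has size greater than $n/2$ lies on the heavy path, so there is at most one such node at depth $\ell$. On the event that there is one, the part of $\tau_n$ outside its subtree has density $\mathbf 1_{\{\Sigma<n/2\}}\,q_{n-\Sigma}/q_n$ with respect to the law of $\mathcal K$. Given this part, the subtree is a copy of $\tau_{n-\Sigma}$.

Filling the slot with any possible tree produces a possible tree, so $\Sigma$ is a multiple of the span of $I$. By \eqref{llt}, the density is therefore at least $1-o(1)$ on $\{\Sigma\leq n/3\}$. It follows that, with probability at least $1-2\eps-o(1)$, we can couple $X_n$ to within $\eps n^\theta$ of the value of $\tau_{n-\Sigma}$. The same holds for $X_{n'}$ and $\tau_{n'-\Sigma}$, with the same $\ell$.

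Given the rules on the path, and on $\{N\geq n^{1/\gamma}/B\}$, the variable $\Sigma$ is a sum of $\lfloor n^{1/\gamma}/B\rfloor$ independent copies of $|\T|$ plus an independent remainder. By \eqref{llt}, this sum divided by $n$ has a stable limit. By Gnedenko's local limit theorem \cite[Theorem 4.2.1]{IL}, its rescaled point probabilities converge uniformly to the continuous stable density. By Scheff\'e's lemma, a shift by $n'-n=o(n)$ thus changes its law by $o(1)$ in total variation. Hence $n-\Sigma$ and $n'-\Sigma$ are at total variation distance at most $\eps+o(1)$. Altogether, we can achieve $|X_n-X_{n'}|\leq2\eps n^\theta$ with probability at least $1-5\eps-o(1)$.

For tightness, note that in this coupling $X_n$ is at least the value of each side tree. By Theorem \ref{thm:tail}, $\limsup_n\Prob{X_n\leq yn^\theta}\leq2\eps+\exp(-cy^{-1/r}/B)$. Let $y\to0$ and then $\eps\to0$.
\end{proof}

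\begin{proof}[Proof of Theorem \ref{thm:main}]
For $z>0$, let $\mu_{n,z}$ be the law of $X_j/(\bar cn^\theta)$, where $j$ is the first element of $I$ with $j\geq zn$. Regard it as a probability measure on the compact space $[0,\infty]$. By Lemma \ref{lem:heavy}, the maps $z\mapsto\mu_{n,z}$ are asymptotically equicontinuous. So every subsequence has a further subsequence along which $\mu_{n,z}\to\mu_z$ for all $z>0$, with $\mu_z$ continuous in $z$.

Fix $t,y>0$, and take $\lambda=t/n$ and $x=y\bar cn^\theta$. By Theorem \ref{thm:tail} and \eqref{delta}, $u(x)/\delta\to s:=y^{-1/r}t^{-1/\gamma}$. By \eqref{hmeaning} and Proposition \ref{prop:h},
$$\frac{\sum_jq_j(1-e^{-tj/n})\Prob{X_j\leq x}}{\sum_jq_j(1-e^{-tj/n})}=h_\lambda\Big(\frac{u(x)}\delta\Big)-\frac{u(x)}\delta\to h(s)-s.$$
For all but countably many $y$, we have $\mu_z(\{y\})=0$ for almost every $z$. For those $y$ and all $t>0$, \eqref{llt} and dominated convergence give
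\begin{align}\label{laplace}
\int_0^\infty(1-e^{-tz})\,\mu_z([0,y])\,\Pi(dz)=t^{1/\gamma}\big(h(s)-s\big).
\end{align}
The derivative in $t$ of the left-hand side is a Laplace transform. So \eqref{laplace} determines $\mu_z$ for almost every $z$, and by continuity for every $z$. Thus the whole sequence converges. If $W$ has law $\mu_1$, then $\mu_z$ is the law of $z^\theta W$, and a change of variables shows that \eqref{laplace} is equivalent to \eqref{Wlaw}. Letting $s\to0$ in \eqref{Wlaw} gives $W<\infty$. Lemma \ref{lem:heavy} gives $W>0$.

We are left with the support. Rewrite \eqref{Wlaw} as
$$1+s-h(s)=s\int_0^\infty\big(1-e^{-z/s^\gamma}\big)\Prob{z^\theta W>1}\Pi(dz).$$
Since $h'\leq1$ and $h(a)\geq a$, \eqref{heq} gives $h(s)^\gamma-1\leq s^\gamma$, so $h(s)-1=o(s)$. Dividing by $s$ and letting $s\to0$, we find $\int\Prob{z^\theta W>1}\Pi(dz)=1$. Hence
$$h(s)-1=s\int_0^\infty e^{-z/s^\gamma}\,\Prob{z^\theta W>1}\Pi(dz).$$
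If $W$ were bounded, this would give $\log(h(s)-1)\sim-cs^{-\gamma}$ as $s\to0$, for some $c\in(0,\infty)$. But $sD_r$ contains all increasing tuples with entries in $(s,k^{1/r}s)$. So \eqref{heq} yields, for small $s$,
$$h(s)-1\geq C^{-1}\big(h(k^{1/r}s)-h(s)\big)^k.$$
Taking logarithms gives $k^{1-\gamma/r}\geq1$, which contradicts $r<\gamma$.
\end{proof}

\section{Applications}\label{sec:appl}

In each case, we only have to exhibit the rule and compute $p$. Encodings of these structures by decorated Galton-Watson trees are well established; see \cite{DJS, BBFS}. We choose versions in which different nodes carry independent rules.

\subsection{Cycles in 2-trees}

\begin{thm}
Take a uniform labeled $2$-tree on $n$ vertices and a uniform edge in it. Let $\mathcal L_n$ be the length of the longest cycle through this edge. Then $\mathcal L_n/n^{\theta(1/2)}\tod cW_{1/2}$ for some $c>0$. The longest cycle in the graph has length between $\mathcal L_n$ and $2\mathcal L_n$.
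\end{thm}
\begin{proof}
Orient the chosen edge at random and take it as the root. A $2$-tree rooted at an edge consists of a set of triangles on that edge, with a rooted $2$-tree on each of the two other sides of every triangle. Let the edges be the nodes of a tree, and order the triangles on each edge at random. The probability of a given tree is proportional to the product of $1/(\xi/2)!$ over its nodes. So we obtain $\tau_{2n-3}$, with unit weights and $\xi/2$ Poisson of mean $1/2$.

Let the value of an edge be the length of the longest path between its ends in the $2$-tree rooted at it. This is $\max(1,x_1+x_2,x_3+x_4,\dots)$. It has the form \eqref{rec}, where the maximal admissible sets are the pairs $\{2i-1,2i\}$, $c_\emptyset=1$, and all other rewards are zero. Here $\sigma^2=2$ and $p=1/2$. Since $\mathcal L_n=X_{2n-3}+1$, Theorem \ref{thm:main} applies.

Given any cycle, consider a deepest edge whose rooted $2$-tree contains it. The cycle is the union of two paths between the ends of this edge. Each has length at most $X_{2n-3}$.
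\end{proof}

\subsection{Increasing subsequences}
The inflation $\pi[\sigma_1,\dots,\sigma_j]$ replaces the $i$-th entry of the permutation $\pi$ by a block of consecutive values ordered like $\sigma_i$. One writes $\sigma_1\oplus\sigma_2=12[\sigma_1,\sigma_2]$ and $\sigma_1\ominus\sigma_2=21[\sigma_1,\sigma_2]$. A permutation of size at least four is \emph{simple} if it is not a non-trivial inflation.

Let $\mathcal P$ be a permutation class that contains $12$ and $21$ and is closed under inflation. Let $S(x)$ be the generating function of its simple permutations. The standard regime of \cite{BBF} is the condition
\begin{align}\label{standard}
S'(x)>\frac2{(1+x)^2}-1\quad\text{for some $x>0$ below the radius of convergence of $S$}.
\end{align}
It holds whenever $\mathcal P$ has finitely many simple permutations. The separable permutations are the case $S=0$.

\begin{thm}
Assume \eqref{standard}. There are $p\in(0,1)$ and $c>0$ such that the longest increasing subsequence of a uniform permutation of size $n$ in $\mathcal P$ satisfies $\mathrm{LIS}_n/n^{\theta(p)}\tod cW_p$. For separable permutations, $p=1/2$.
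\end{thm}
\begin{proof}
By the substitution decomposition \cite{AA}, every $\sigma\in\mathcal P$ of size at least two has exactly one representation of one of the following forms, with all blocks in $\mathcal P$:
\begin{itemize}
\item $\sigma_1\oplus\sigma'$, where $\sigma'$ is not a $\oplus$-sum;
\item $\sigma_1\ominus\sigma'$, where $\sigma'$ is not a $\ominus$-sum;
\item $\pi[\sigma_1,\dots,\sigma_{j-1},\sigma']$, where $\pi\in\mathcal P$ is simple.
\end{itemize}
Repeat this on $\sigma'$ until a single entry remains. The steps form a word in $\oplus$, $\ominus$ and simple permutations, subject only to the absence of $\oplus\oplus$ and $\ominus\ominus$. The word determines a permutation $\rho$ with $\sigma=\rho[\sigma_1,\dots,\sigma_\xi,1]$, and the blocks $\sigma_1,\dots,\sigma_\xi\in\mathcal P$ are unconstrained. Recursing on the blocks gives a bijection with ordered trees on $n$ nodes, each carrying a word.

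Counted by $\xi$, the words have generating function
$$\phi(x)=\Big(1-\frac{2x}{1+x}-\frac{S(x)}x\Big)^{-1},\qquad\text{and}\qquad\Big(\frac x{\phi(x)}\Big)'=\frac2{(1+x)^2}-1-S'(x).$$
By \eqref{standard}, the derivative has a first positive zero $x_0$ below the radius of convergence of $S$. As $1/\phi$ is positive on $[0,x_0]$, Pringsheim's theorem shows that the series $\phi$ converges beyond $x_0$. Give each word the probability $x_0^\xi/\phi(x_0)$. Then $\E{\xi}=1$, all moments of $\xi$ are finite, and the uniform permutation corresponds to $\tau_n$ with unit weights.

Call $A\subseteq\{1,\dots,\xi\}$ admissible if $\rho$ is increasing on $A$. Let $c_A=1$ if $\rho$ is increasing on $A\cup\{\xi+1\}$, and $c_A=0$ otherwise. Then $X_n=\mathrm{LIS}_n$. The words $\oplus\ominus$ and $\ominus\oplus$ show that the number $p$ in \eqref{defp} lies in $(0,1)$, so Theorem \ref{thm:main} applies. If $S=0$, exchanging $\oplus$ and $\ominus$ exchanges admissible and inadmissible pairs. Hence $p=1/2$.
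\end{proof}

\subsection{Cliques in cographs}
This is the one application that needs non-constant weights.

\begin{thm}
The clique number of a uniform labeled cograph on $n$ vertices satisfies $\omega_n/n^{\theta(1/2)}\tod cW_{1/2}$ for some $c>0$. The same holds for its independence number.
\end{thm}
\begin{proof}
Cographs are closed under complementation, so the two statements are equivalent. For $n\geq2$, exactly one of a cograph and its complement is connected. It follows that a connected cograph is a single vertex, or the complete join of at least two blocks. Each block is a single vertex or a disjoint union of at least two connected cographs.

With $g(x)=e^x-1-x$, the exponential generating function $H$ of connected cographs thus satisfies
$$H=z+g(H)=z+g(z+g(H)).$$
Put $a=\log2$ and $z_0=2\log2-1$, so that $g'(a)=1$ and $z_0+g(a)=a$. By the smooth implicit-function schema \cite[Theorem VII.3]{FS}, $H(z_0)=a$ and $[z^n]H\sim cn^{-3/2}z_0^{-n}$.

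Regard a connected cograph as a node. Its children are the connected cographs inside its blocks, and its weight is the number of blocks that are single vertices. A one-vertex graph is a leaf of weight one. Ordering blocks and children at random, we obtain $\tau_n$ for a rule with
$$\E{z^wx^\xi}=\frac1a\Big(z_0z+g\big(z_0z+g(ax)\big)\Big).$$
This rule has $\E{\xi}=g'(a)^2=1$ and finite moments of all orders. Condition \eqref{llt} holds because $q_n=z_0^n[z^n]H/a$.

The clique number obeys \eqref{rec}, where $c_A=w$ and a set is admissible if it has at most one child in each block. Differentiating twice in $x$ gives $a\sigma^2=g''(a)g'(a)^2+g'(a)g''(a)$. The first term counts pairs in different blocks, and the second counts pairs in the same block. The terms are equal, so $p=1/2$. Theorem \ref{thm:main} gives the result for connected cographs.

In a uniform disconnected cograph, the probability that the largest component has $n-j$ vertices tends to $z_0^j[z^j]g'(H(z))$. These limits sum to $g'(a)=1$. So the largest component misses only $O(1)$ vertices in probability, and it is uniform given its vertex set. The limit is therefore the same.
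\end{proof}

\section*{Appendix A: proofs of \eqref{expand} and Proposition \ref{prop:root}}

We take $\eta<\min(1/2,\,r_0-\gamma+1)$. Under (S), we also take $\eta$ smaller than $2-\gamma$ and than the error exponent in the tail of $\xi$.

\begin{proof}[Proof of \eqref{expand}]
Under (F), this is Taylor's formula, with $c_\psi=\sigma^2/2$ and $f(0)=p\sigma^2$.

Under (S), choose $c_\psi$ so that
$$\sum_{j\geq0}\Prob{\xi>j}z^j=-c_\psi(1-z)^{\gamma-1}+E(z),$$
where the coefficients of $E$ are $O(j^{-\gamma-\eta})$. Then $E(1)=\E{\xi}=1$. For each $i\geq0$, the $i$-th derivative of $1-E(1-s)$ is $O(s^{\gamma-1+\eta-i})$. The left-hand side of the display equals $(1-\varphi(z))/(1-z)$, so
$$\psi(s)=c_\psi s^\gamma+s\big(1-E(1-s)\big).$$
Differentiate, and use $f(s)=\varphi^{(k)}(1-s)=(-1)^k\psi^{(k)}(s)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:root}]
On $\{\chi=1,V_k<\infty\}$, the vector $V$ has density $s^kf(sa_k)$, where we set $f=0$ on $(1,\infty)$. By \eqref{expand}, for all $a_k>1$ this density equals
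$$\psi(s)\,\kappa a_k^{\gamma-k}\big(1+O((sa_k)^\eta)\big).$$
So \eqref{dens} follows once we know that $a_k^{\gamma-k+\eta}$ is integrable over $D_{r_0}$. On this set, $a_1^{-r_0}>\max(1/k,\,1-ka_2^{-r_0})$, and hence $a_1-1\leq Ca_2^{-r_0}$. Integrating over $a_1$ and over $a_3,\dots,a_k$ leaves at most
\begin{align}\label{finite}
C\int_1^\infty a_2^{\gamma-2+\eta-r_0}\,da_2<\infty.
\end{align}

The event in \eqref{ideal} coincides with $\{\chi=1,V\in D_\rho\}$, except on $\{2\leq\xi<k\}$, which can only occur under (S). There, $(V_1,V_2)$ has density at most $Cs^2\mathbf 1_{\{a_2\leq1/s\}}\leq Cs^{\gamma+\eta}a_2^{\gamma-2+\eta}$. The event again forces $V_1-1\leq CV_2^{-r_0}$. By \eqref{finite}, the contribution is $O(s^{\gamma+\eta})$. This proves \eqref{ideal}.

We turn to \eqref{layer}. Under (S), $BZ>1/2$ is impossible for small $s$ and large $K$. Under (F), we have $1<r_0<2$, and for large $K$ the event implies $w>cs^{-r_0}$ or $V_3\leq C\xi$. The first has probability $O(s^{2r_0})$. By a union bound over triples of children, the second has probability at most
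$$\E{\min\big(1,(C\xi^2s)^3\big)}\leq Cs^{5/2}\E{\xi^5}.$$
Both are $O(\psi(s)s^\eta)$.

Now suppose that $V_1>1$ and $|Y_\rho-1|\leq BZ\leq1/2$. Then $1<V_1\leq(2k)^{1/r_0}$. On this range the derivative of $a\mapsto a^{-\rho}$ is bounded away from zero. Fix a child $i$, and condition on the rule and on all $U_j$ with $j\neq i$. On the event that $U_i$ is the smallest, these data determine $\chi,V_2,V_3,\dots$ and $Z$. Call the resulting error term $Z^{(i)}$. Our event then confines $U_i$ to an interval of length at most $CsZ^{(i)}$. Its probability is therefore at most $Cs\,\E{\sum_{i\leq\xi}Z^{(i)}}$.

We bound the three terms of $Z$ in turn. The first contributes $Cs^{1+r_0}\E{\xi w}$. For the second, the densities of $\min_{j\neq i}U_j$, summed over $i$ and averaged over the rule, add up to $\psi''$. So it contributes at most
$$Cs\int_0^1\max(t/s,K)^{-r_0}\,t^{\gamma-2}\,dt\leq Cs^\gamma K^{\gamma-1-r_0}.$$
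The third appears only under (F). Bounding $V_3^{-r_0}$ by a sum over pairs of children other than $i$, we see that it contributes at most
$$Cs^{1+r_0}\,\E{\xi^4}\,\E{\max(U_1,U_2)^{-r_0}}\leq Cs^{1+r_0}.$$
Since $\eta<r_0-\gamma+1$, all three are $O(\psi(s)(s^\eta+K^{-\eta}))$.
\end{proof}

\end{document}
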